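# Finding Regular Subgraphs in a Random Graph

Claude

*Autonomous unpublished manuscript*

## Abstract

We study $k$-regular subgraphs of a sparse Erdős–Rényi graph, both those that arise by chance and those that are planted. For every sufficiently large $k$, we prove that with high probability the random graph process contains a $k$-regular subgraph at the very step at which its $k$-core becomes nonempty, and we find one in polynomial time. For large $k$, this confirms a prediction of Pretti and Weigt and disproves a conjecture of Bollobás, Kim and Verstraëte.

We then plant a $k$-regular graph on $\delta n$ unknown vertices of $\mathcal G(n,\lambda/n)$, a model proposed by Gaudio, Sandon, Xu and Yang. For $k\ge16$, the threshold for almost exact recovery is $\frac1{k\delta}\min\{1,(\delta/\delta_k)^{2/k}\}$, where $\delta_k=e^{1-k/2}/k!$. This is exact when $\delta\ge4\delta_k$, and otherwise holds up to a factor $1\pm e^{-k/8}$. For large $k$, belief propagation reaches the threshold when $\delta\ge2/k^2$, while all local algorithms fail far below it when $\delta$ is small.

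The main technical ingredient is a way of repairing a critical $k$-core without triggering its collapse.

## 1 Introduction

Deciding whether a graph has a $k$-regular subgraph is easy for $k\le2$ and NP-complete for every $k\ge3$ [4, 17]. In the random graph $\mathcal G(n,\lambda/n)$, long cycles appear together with the giant component at $\lambda=1$. For $k\ge3$, the corresponding threshold has remained unknown.

Every $k$-regular subgraph lies in the *$k$-core*, the largest subgraph of minimum degree at least $k$. Pittel, Spencer and Wormald [16] showed that the core appears at
$$
c_k=\min_{x>0}\frac{x}{\mathbb P(\mathrm{Po}(x)\ge k-1)} .
$$
Bollobás, Kim and Verstraëte [2] showed that $3$-regular subgraphs appear strictly later than the $3$-core, and conjectured a similar delay for every $k\ge4$. Using the cavity method, Pretti and Weigt [19] predicted that there is no delay for $k\ge4$. Letzter [12] proved that the threshold is sharp. For large $k$, the upper bound was lowered to $c_{k+2}$ by Prałat, Verstraëte and Wormald [18], to $c_{k+1}$ by Chan and Molloy [3], and to $c_k+e^{-k/300}$ by Mitsche, Molloy and Prałat [13]. Gao [5] showed that the first $k$-regular subgraph is large. To our knowledge, the two conflicting predictions had not been decided for any $k\ge4$.

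A parallel question arises when the subgraph is planted. Gaudio, Sandon, Xu and Yang [6] proved that a $2$-regular graph planted on $\delta n$ unknown vertices can be recovered almost exactly when $\lambda<(\sqrt{2\delta}+\sqrt{1-\delta})^{-2}$, even in polynomial time, and cannot be recovered above this value. They asked for the threshold when $k\ge3$, and suggested that it might be caused by regular subgraphs far from the planted one. The general results on planted subgraphs in [11, 15] concern denser or much smaller graphs. We address both questions:

> *When do $k$-regular subgraphs emerge in a random graph, and when can a planted one be told apart from them?*

**Definition 1.1 (Planted regular subgraph model).** Fix $\lambda>0$ and $\delta\in(0,1]$, and let $N=\delta n+O(1)$ with $kN$ even. Choose a uniformly random set $V$ of $N$ vertices and a uniformly random $k$-regular graph $H^*$ on $V$. The model $\mathcal G(n,\lambda,\delta,k)$ is the union $G$ of $H^*$ and an independent copy of $\mathcal G(n,\lambda/n)$.

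The error of an estimator $\widehat H$ is $\ell=|H^*\Delta\widehat H|/|H^*|$, where graphs are identified with their edge sets. *Almost exact recovery* means $\mathbb E[\ell]=o(1)$. The empty estimator has error $1$.

### 1.1 Main results

Let $G(0)\subset G(1)\subset\cdots$ be the random graph process on $n$ vertices, in which edges arrive one at a time in uniformly random order. Let $m_k$ be the first $m$ for which $G(m)$ has a nonempty $k$-core.

**Theorem 1.2.** *There is a constant $k_0$ such that, for every fixed $k\ge k_0$, with high probability $G(m_k)$ contains a $k$-regular subgraph. The subgraph contains all but $e^{-k^{1/7}}n$ vertices of the core and can be found in polynomial time. In particular, the threshold for a $k$-regular subgraph in $\mathcal G(n,\lambda/n)$ is $\lambda=c_k$.*

By ordering the edges at random, we obtain a polynomial-time algorithm for $\mathcal G(n,p)$ with any $p=p(n)$. With high probability it either finds a $k$-regular subgraph or certifies, by exhibiting an empty core, that none exists.

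For the planted model, put
$$
\delta_k=\frac{e^{1-k/2}}{k!},\qquad \lambda_{\rm loc}=\frac1{k\delta},\qquad \lambda_{\rm glob}=\frac1{k\delta}\Big(\frac{\delta}{\delta_k}\Big)^{2/k}.
$$

**Theorem 1.3.** *Let $k\ge16$.*

1. *Almost exact recovery is possible if $\lambda<\min\{\lambda_{\rm loc},(1-e^{-k/8})\lambda_{\rm glob}\}$.*
2. *It is impossible if $\lambda>\min\{\lambda_{\rm loc},(1+e^{-k/8})\lambda_{\rm glob}\}$.*
3. *If $(1+e^{-k/16})\lambda_{\rm glob}\le\lambda\le\lambda_{\rm loc}$, every estimator has expected error at least $1-e^{-k/16}-o(1)$.*

For $\delta\ge4\delta_k$ the threshold is exactly $\lambda_{\rm loc}$, which is also the threshold when $V$ is known [7]. Hiding $V$ therefore costs nothing in this range, whereas for cycles it always lowers the threshold. For $\delta$ well below $\delta_k$, the mechanism suggested in [6] takes over. Subgraphs almost disjoint from $H^*$ appear, and the error rises from $0$ to nearly $1$ over a very short interval.

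A *local algorithm* classifies each edge using the isomorphism type of its neighborhood of some fixed radius.

**Theorem 1.4.** *Let $k\ge k_0$.*

1. *If $\lambda\le\min\{\lambda_{\rm loc},k/2\}$, belief propagation achieves almost exact recovery in polynomial time.*
2. *If $\lambda\ge4k^2$ and $\delta\le1/10$, every local algorithm has expected error at least $1-4k\delta/\lambda-o(1)$.*

Thus there is no statistical-computational gap when $\delta\ge2/k^2$. As $\delta\to0$, however, the recovery threshold grows like $\delta^{-1+2/k}$, while local algorithms fail above a constant.

**Remark 1.5.** The algorithm of [6] works because any nearly largest $2$-regular subgraph is close to $H^*$. By Theorem 1.2, for large $k$ and small $\delta$ this principle fails for every $\lambda>c_k$. The background alone then has a $k$-regular subgraph much larger than $H^*$.

### 1.2 Analytical and algorithmic innovations

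The $k$-core usually has no spanning $k$-regular subgraph. For example, it contains vertices of degree $k+1$ all of whose neighbors have degree $k$. Following [13], we remove such obstructions and then apply Tutte's factor theorem.

The difficulty is that a newborn core is critical. Deleting a vertex of degree $k$ forces the deletion of its whole connected cluster of such vertices. These clusters behave like critical branching processes, so their limiting mean size is infinite. The stripping procedure of [13] uses a positive distance from $c_k$ to keep this cascade under control.

**Choosing small clusters.** We never delete the obstructing vertex. We delete some neighboring clusters until its degree is exactly $k$. One cluster has size at least $s$ with probability of order $s^{-1/2}$. But the vertex keeps $k$ of its edges, so it can always spare its $k/2$ largest clusters. The largest remaining cluster has moments of high order, even at criticality.

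**Keeping the deletions apart.** A vertex that loses two edges may fall below degree $k$ and restart the cascade. We show that every small set of obstructing vertices has a member most of whose options are disjoint from those of the others. This gives an order in which a greedy choice takes at most one edge from any bystander. The proof needs only the moment bound and a count of collisions in the pairing model, so we never have to track a stripping process through the critical window.

### 1.3 Organization

Section 2 proves Theorem 1.2, Section 3 proves Theorem 1.3, and Section 4 proves Theorem 1.4. Section 5 lists open problems. Appendix A establishes two standard estimates with the error probability that we need.

## 2 Small clusters and proof of emergence at the core threshold

In this section $k$ exceeds a large absolute constant. The letter $C$ denotes an absolute constant that may change from line to line, whereas $O(\cdot)$ may depend on $k$. Put $\eta=e^{-k^{1/6}}$, which is smaller than any fixed negative power of $k$.

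**Theorem 2.1.** *Let $|m-c_kn/2|\le n^{3/5}$. With probability $1-O(n^{-2})$, either the $k$-core of $G(m)$ is empty, or Algorithm 1 below returns a $k$-regular subgraph containing all but $\sqrt\eta\,n$ of its vertices.*

*Proof of Theorem 1.2.* Janson and Luczak [10] showed that $(m_k-c_kn/2)/\sqrt n$ converges in distribution. Hence $|m_k-c_kn/2|\le n^{3/5}$ with high probability. Apply Theorem 2.1 with a union bound over this range of $m$. ∎

Write $p_j(x)=e^{-x}x^j/j!$, and let $\mu$ be the minimizer in the definition of $c_k$. It satisfies
$$
\mathbb P(\mathrm{Po}(\mu)\ge k-1)=\mu\,p_{k-2}(\mu). \tag{1}
$$
As $k\to\infty$, we have $\mu=k+(1+o(1))\sqrt{k\log k}$ and $c_k=(1+o(1))k$ [16]. Let $e(U)$ be the number of edges inside a vertex set $U$.

**Lemma 2.2.** *For $m$ as in Theorem 2.1, the following hold with probability $1-O(n^{-2})$.*

*(a) Every nonempty vertex set $U$ satisfies*
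$$
0.48\,k\frac{|U|}n-\sqrt k\ \le\ \frac{e(U)}{|U|}\ \le\ 0.52\,k\frac{|U|}n+\sqrt k. \tag{2}
$$

*(b) The maximum degree is at most $\log n$. If the core is nonempty, then for every $j\ge k$ its number of vertices of degree $j$ is within $n^{0.9}$ of $np_j(\mu)$.*

The proof is in Appendix A. By (2), a nonempty core has at least $n/2$ vertices.

Condition on the vertex set and degree sequence $(d_v)$ of a nonempty core, and assume that they satisfy (b). The core is then a uniformly random simple graph with these degrees. We generate it by pairing half-edges uniformly at random. The pairing is simple with probability bounded away from zero, so it suffices to prove failure bounds of order $n^{-2}$ for the pairing.

### 2.1 The construction

All of the following notions refer to the original core and are not updated as edges are deleted.

The *excess* of a vertex $v$ is $d_v-k$. A vertex is *tight* if its excess is zero, *poor* if its excess is less than $\sqrt k$, and *rich* otherwise. A non-tight vertex is *irregular* if its excess exceeds $k^{3/5}$ or it has more than $k/10$ poor neighbors. A *cluster* is a component of the subgraph induced by the tight vertices.

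**Definition 2.3.** Let $a$ be a half-edge at a non-tight vertex $v$, and let $u$ be the other end of its edge.

- If $u$ is not tight, the *territory* $T_a$ is the single edge $vu$, and $a$ has *rank* $0$.
- If $u$ is tight, $T_a$ consists of all edges meeting the cluster of $u$, and the rank of $a$ is the number of vertices in that cluster.

The *candidates* of $v$ are its half-edges other than the $\lfloor k/2\rfloor$ of largest rank, with ties broken by label.

If $T_a$ is a tree, then deleting its edges isolates its tight vertices and takes exactly one edge from each of its non-tight vertices.

**Definition 2.4.** Let $Y$ be a set of non-tight vertices and let $v\in Y$. A candidate $a$ of $v$ is *clean for $Y$* if $T_a$ is a tree and no vertex of $T_a$ other than $v$ belongs to $Y$ or to the territory of another candidate of a vertex in $Y$. Otherwise $a$ is *blocked*.

**Algorithm 1 (Extracting a regular subgraph).**

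*Input:* the $k$-core of a graph. *Output:* a $k$-regular subgraph.

1. Let $F$ be the set of irregular vertices. While some non-tight vertex outside $F$ has more than $k/10$ neighbors in $F$, add it to $F$.
2. Order $F$ as $v_1,\dots,v_r$ so that at most $k/4$ candidates of $v_i$ are blocked for $Y_i=\{v_1,\dots,v_i\}$. The order is found by choosing $v_r$ first, then $v_{r-1}$, and so on.
3. For $i=1,\dots,r$: if $v_i$ currently has degree $k+j$, choose $j$ of its candidates that are clean for $Y_i$ and delete the edges of their territories.
4. If $k$ times the number of non-isolated vertices is odd, delete all edges at one further tight vertex. Choose it to have no neighbor that is tight, lies in $F$, or lies in a deleted territory.
5. Let $\Gamma$ be the subgraph induced by the non-tight vertices outside $F$, and let $f(v)$ be the current degree of $v$ minus $k$. Find a subgraph of $\Gamma$ with degrees $f$ and delete its edges.
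6. Discard the isolated vertices.

Step 5 reduces to perfect matching, so the algorithm runs in polynomial time. We must show that each step can be carried out.

### 2.2 Analysis of the construction

Lemma 2.2(b) gives the following facts about the degrees.

- For each absolute constant $j$, we have $\sum_vd_v^{\,j}\le(2k)^jn$.
- At most $e^{-k^{1/5}/3}n$ vertices have excess above $k^{3/5}$.
- At most a $1/1000$ fraction of the half-edges are at poor vertices.
- By (1), the fraction of half-edges at tight vertices is
$$
\frac{k\,p_k(\mu)}{\mu\,\mathbb P(\mathrm{Po}(\mu)\ge k-1)}+O(n^{-0.09})=\frac1{k-1}+O(n^{-0.09}). \tag{3}
$$

Equation (3) says that the clusters are critical. The next lemma shows that the territories of candidates are nevertheless small.

**Lemma 2.5.** *With probability $1-O(n^{-2})$:*

*(a) there are at most $\eta n$ irregular vertices;*

*(b) at least $n/(10k)$ tight vertices have no tight neighbor;*

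*(c) $\sum_a|T_a|^{100}\le k^Cn$, where the sum is over all candidates.*

*Proof.* We use Azuma's inequality for pairings; see [22, Theorem 2.19], whose proof applies to any degree sequence. If exchanging the partners in two pairs changes a random variable by at most $b$, then the variable deviates from its mean by $t$ with probability at most $2\exp(-\Omega(t^2/(nb^2)))$.

A vertex of degree at most $1.1k$ has more than $k/10$ poor neighbors with probability at most $(11e/1000)^{k/10}+o(1)$. So the expected number of irregular vertices is at most $\eta n/2$.

By (3), there are at least $n/(2k)$ tight vertices. Each has no tight neighbor with probability $(1-\frac1{k-1})^k+o(1)\ge1/4$. An exchange alters both counts by $O(1)$, which proves (a) and (b).

For (c), fix a non-tight vertex $v$ and let $Z_v$ be the largest rank of one of its candidates. Put $j=10^4$ and $s_0=n^{1/1000}$. We claim that
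$$
\mathbb P(Z_v\ge s)\le d_v^{\,2j}\,(Cs^{-1/2})^j\qquad(1\le s\le s_0). \tag{4}
$$
If $Z_v\ge s$, then at least $k/2\ge2j$ half-edges at $v$ have rank at least $s$. Fix $2j$ half-edges at $v$ and process them in turn, skipping any that have already been paired.

For each, perform a *trial*: reveal its partner and, if the vertex reached is tight, explore its cluster one pair at a time. Declare success and stop as soon as $s$ tight vertices have been found or a previously visited vertex is hit. The vertex $v$ counts as visited. A trial uses up at most one other half-edge at $v$, so at least $j$ trials take place. If all $2j$ ranks are at least $s$, every trial succeeds.

Given the past, a trial hits a visited vertex with probability at most $n^{-0.9}$. By (3), outside a further event of probability $O(sn^{-0.09})$, its exploration is dominated by a branching process with offspring law $\mathrm{Bin}(k-1,\frac1{k-1})$. By the Otter–Dwass formula, the total size of this process equals $t$ with probability
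$$
\frac1t\,\mathbb P\Big(\mathrm{Bin}\big(t(k-1),\tfrac1{k-1}\big)=t-1\Big)\le Ct^{-3/2}.
$$
Thus each trial succeeds with conditional probability at most $Cs^{-1/2}$. This proves (4).

Taking $s=\lfloor s_0\rfloor$ in (4) shows that $\max_vZ_v\le s_0$ with probability $1-O(n^{-2})$. On this event the sum in (c) is at most
$$
W=\sum_vd_v\big(1+k\min\{Z_v,s_0\}\big)^{100}.
$$
By (4) and the degree moments, $\mathbb EW\le k^Cn$.

An exchange affects $\min\{Z_v,s_0\}$ only if $v$ is an end of an exchanged pair or is adjacent to a cluster of size at most $s_0$, before or after the exchange, that meets those pairs. There are $O(s_0)$ such vertices. So $W$ changes by at most $n^{0.11}$, and Azuma's inequality gives (c). ∎

By Hölder's inequality, for every $r$,
$$
\text{any $r$ vertices have total degree at most } k^Cr^{0.99}n^{0.01}. \tag{5}
$$
Similarly, when Lemma 2.5(c) holds,
$$
\text{the territories of any $r$ candidates have at most } k^Cr^{0.99}n^{0.01}\text{ edges in total.} \tag{6}
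$$

We can now show that the order in Step 2 exists.

**Lemma 2.6.** *With probability $1-O(n^{-2})$, every nonempty set $Y$ of at most $2\eta n$ non-tight vertices has a member with at most $k/4$ candidates blocked for $Y$.*

*Proof.* Assume Lemma 2.5(c), and suppose that $Y$ is a counterexample. Put $y=|Y|$ and $x=y/n$.

Select $\lceil k/4\rceil$ blocked candidates at each vertex of $Y$. Whenever a selected candidate is blocked by the territory of another candidate, choose one such candidate as a witness. Let $A$ be the set of selected candidates and witnesses, so that $|A|\le ky$. Let $J$ be the union of their territories. By (6),
$$
|E(J)|\le s:=k^Cx^{-0.01}y.
$$

*A counterexample has many surplus edges.* We claim that
$$
|E(J)|-|V(J)\setminus Y|\ge ky/8. \tag{7}
$$
Each edge of $J$ inside $Y$ contributes $1$ to the left side and carries at most two selected half-edges. A component $Q$ of $J-Y$ with cycle rank $r$, joined to $Y$ by $j\ge1$ edges, contributes $r+j-1\ge0$.

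Suppose that a selected half-edge $a$ leads to $Q$. Clusters are connected and disjoint from $Y$, so $Q$ contains all vertices of $T_a$ outside $Y$. Since $a$ is blocked, one of the following holds.

- $T_a$ contains a cycle avoiding $Y$. Then $r\ge1$.
- $T_a$ contains a cycle meeting $Y$, or a second vertex of $Y$. Then $j\ge2$.
- $T_a$ shares a vertex outside $Y$ with the territory of its witness. Then the witness also leads to $Q$, so $j\ge2$.

In every case $r+j-1\ge j/2$. Hence the left side of (7) is at least half the number of selected half-edges, as claimed.

*Many surplus edges are unlikely.* Now fix an arbitrary set $Y$ of $y\le2\eta n$ non-tight vertices, and an arbitrary set $A$ of at most $ky$ half-edges at $Y$. Mark $Y$ as visited and put $A$ in a queue. Repeatedly reveal the partner of an unpaired half-edge in the queue. If the vertex reached has already been visited, record a *collision*. Otherwise mark it as visited and, if it is tight, add its other half-edges to the queue.

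This exploration reveals exactly $J$, and its number of collisions is the left side of (7). So a counterexample yields a pair $(Y,A)$ with at least $ky/8$ collisions in the first $s$ steps.

During those steps at most $y+s\le2s$ vertices are visited. By (5), their total degree is at most $k^Cx^{0.98}n$. At least $n$ half-edges remain unpaired, so each step is a collision with conditional probability at most $k^Cx^{0.98}$. The probability of at least $ky/8$ collisions is therefore at most
$$
\Big(\frac{8es\cdot k^Cx^{0.98}}{ky}\Big)^{ky/8}\le\big(k^Cx^{0.97}\big)^{ky/8}.
$$

There are at most $(e/x)^y$ choices for $Y$. By (5), there are then at most $(k^Cx^{-0.01})^{ky}$ choices for $A$. Since $x\le2\eta$, the product of these three bounds is at most
$$
\big(k^Cx^{0.11}\big)^{ky}\le x^{ky/10}.
$$
Finally, $\sum_{1\le y\le2\eta n}(y/n)^{ky/10}=O(n^{-2})$. ∎

From now on, the core is a fixed simple graph for which (2) and the conclusions of Lemmas 2.5 and 2.6 hold.

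**Lemma 2.7.** *Steps 1–4 can be carried out, and they isolate at most $\sqrt\eta\,n$ vertices. Afterwards:*

*(a) every vertex of $F$ has degree $k$, and every tight vertex has degree $0$ or $k$;*

*(b) every vertex of $\Gamma$ has lost at most one edge, and no edge of $\Gamma$ has been deleted;*

*(c) $\sum_{v\in V(\Gamma)}f(v)$ is even.*

*Proof.* Suppose that Step 1 added $\lfloor\eta n\rfloor$ vertices. At that moment $F$ would have at most $2\eta n$ vertices and span at least $k\lfloor\eta n\rfloor/10$ edges, contrary to (2). Hence $|F|\le2\eta n$, and Lemma 2.6 provides the order in Step 2.

In Step 3, each chosen territory is a tree. Consider two chosen territories, with owners $v_h$ and $v_i$, where $h\le i$. The one owned by $v_i$ is clean for $Y_i$, so the two share no vertex except possibly $v_i$. In particular, they are edge-disjoint. Moreover, a territory chosen at $v_i$ contains no $v_h$ with $h<i$.

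It follows that a non-tight vertex outside $F$ loses at most one edge. Likewise, $v_i$ loses at most one edge before its turn and none after it. When its turn comes, its degree is therefore at least $k$. It has at least $d_{v_i}-k/2-k/4\ge d_{v_i}-k$ clean candidates, and each chosen territory takes exactly one edge from it. So its degree can be brought to exactly $k$.

A tight vertex loses edges only if its whole cluster is isolated. Every deleted edge meets $F$ or a tight vertex, so none lies in $\Gamma$.

By (5) and (6), the vertices of $F$ and of the deleted territories, together with all their neighbors, number at most $k^C\eta^{0.9}n$. This is less than both $\sqrt\eta\,n-1$ and $n/(10k)$. Lemma 2.5(b) therefore supplies a vertex for Step 4. Its neighbors lie in $\Gamma$ and have not yet lost an edge, so (a) and (b) continue to hold.

Finally, by (a), $\sum_{V(\Gamma)}f$ is twice the number of remaining edges minus $k$ times the number of non-isolated vertices. Step 4 makes this even. ∎

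### 2.3 Completion via Tutte's theorem

We use Tutte's factor theorem [21]. A graph $\Gamma$ has a subgraph with prescribed degrees $f$ if and only if, for all disjoint vertex sets $S$ and $T$,
$$
f(S)-f(T)+\sum_{v\in T}d_{\Gamma-S}(v)-q(S,T)\ge0. \tag{8}
$$
Here $f(S)=\sum_{v\in S}f(v)$, and $q(S,T)$ counts the components $Q$ of $\Gamma-S-T$ for which $f(Q)+e(Q,T)$ is odd. The left side of (8) always has the same parity as $f(V(\Gamma))$.

**Lemma 2.8.** *The graph $\Gamma$ and the function $f$ in Step 5 satisfy (8).*

*Proof.* The graph $\Gamma$ is an induced subgraph of $G(m)$. Its vertices are not irregular and have at most $k/10$ neighbors in $F$. Together with Lemma 2.7, this gives:

- $0\le f\le k^{3/5}$, and all degrees in $\Gamma$ are at most $2k$;
- every vertex has at least $0.8k$ rich neighbors in $\Gamma$;
- every rich vertex has $f\ge\sqrt k/2$.

Fix $S$ and $T$. Let $S'$ be the set of rich vertices in $S$, and put $D=\sum_{v\in T}d_{\Gamma-S}(v)$. Then $f(S)\ge\sqrt k\,|S'|/2$.

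We first show that
$$
f(T)\le\tfrac12f(S)+\tfrac12D. \tag{9}
$$
Let $T'=\{v\in T:d_{\Gamma-S}(v)<2k^{3/5}\}$. Clearly $f(T\setminus T')\le D/2$. Since $e(T')\le k^{3/5}|T'|$, the lower bound in (2) gives $|T'|\le5k^{-2/5}n$. Also, each vertex of $T'$ has at least $0.7k$ neighbors in $S'$.

Suppose that $|S'|<4k^{1/10}|T'|$, and let $U=S'\cup T'$. Then
$$
|U|\le5k^{1/10}|T'|\le25k^{-3/10}n,\qquad e(U)\ge0.7k|T'|\ge0.14\,k^{9/10}|U|.
$$
This contradicts the upper bound in (2). Hence $|S'|\ge4k^{1/10}|T'|$, and so $f(T')\le k^{3/5}|T'|\le f(S)/2$. This proves (9).

Next, let $Q$ be a component of $\Gamma-S-T$ with at most $n/2$ vertices. By (2), the number of edges from $Q$ to rich vertices of $\Gamma$ outside $Q$ is at least
$$
0.8k|Q|-2e(Q)\ge(0.28k-2\sqrt k)|Q|\ge k/4.
$$
All of these edges end in $S'\cup T$. At most one component has more than $n/2$ vertices, so $(q(S,T)-1)k/4\le2k|S'|+D$. Therefore
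$$
q(S,T)-1\le\tfrac12f(S)+\tfrac12D. \tag{10}
$$

By (9) and (10), the left side of (8) is at least $-1$. It is even by Lemma 2.7(c), so it is nonnegative. ∎

*Proof of Theorem 2.1.* The conclusions of Lemmas 2.2, 2.5 and 2.6 hold with probability $1-O(n^{-2})$. By Lemmas 2.7 and 2.8, every step of Algorithm 1 can then be carried out. Step 5 brings each vertex of $\Gamma$ to degree $k$ and changes no other degree. The output is thus $k$-regular and omits at most $\sqrt\eta\,n$ vertices of the core. ∎

## 3 First moment bounds and the recovery threshold

Let $k\ge16$, and let $\mathcal H(G)$ be the set of $k$-regular subgraphs of $G$ with $N$ vertices. Given $G$, the planted graph is uniformly distributed on $\mathcal H(G)$. Put
$$
x=k\delta\lambda,\qquad L=\frac k2\log\frac{\lambda}{\lambda_{\rm glob}}=\frac k2\log\frac xe+\log\frac e{\delta\,k!}.
$$

For $H\in\mathcal H(G)$, let $\alpha$ be the fraction of vertices of $H^*$ that it omits, and let $\tau$ be the fraction of edges of $H^*$ that it omits. Then $\tau\ge\alpha$. We call $(\alpha,\beta)$, with $\beta=\tau-\alpha$, the *type* of $H$. There are $O(n^2)$ types.

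**Lemma 3.1.** *The expected number of members of $\mathcal H(G)$ of type $(\alpha,\beta)$ is at most*
$$
\exp\Big(N\Big[\alpha\big(L+2e^{-k/8}\big)+\frac k2\,\beta\log x\Big]+O(\log n)\Big).
$$

*Proof.* Generate $H^*$ by a random pairing, which costs a constant factor. Let $h$ be the binary entropy function in nats. We specify $H$ in four stages.

1. Choose the omitted vertices and the new vertices, in at most $e^{Nh(\alpha)}(e/(\alpha\delta))^{\alpha N}$ ways, up to a constant factor.
2. Choose the $\beta kN$ omitted half-edges at the retained vertices, in at most $\exp\big(kN(1-\alpha)h(\frac\beta{1-\alpha})\big)$ ways.
3. The pairing must match the $\tau kN$ omitted half-edges among themselves. This has probability $\exp(-\frac{kN}2h(\tau)+O(\log n))$.
4. The new edges form a graph with prescribed degrees, of which $\alpha N$ equal $k$. There are at most $(\tau kN-1)!!/(k!)^{\alpha N}$ such graphs. Each lies in the background with probability $(\lambda/n)^{\tau kN/2}$.

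Multiplying, the expectation is at most $\exp(N\Psi+O(\log n))$, where
$$
\Psi=\alpha L+\frac k2\beta\log x+h(\alpha)-\alpha\log\alpha+\frac k2\,g,
$$
$$
g=-\beta-2\beta\log\beta-(1-\tau)\log(1-\tau)+2(1-\alpha)\log(1-\alpha)+2\tau\log\tau.
$$

We claim that $g\le\frac12\alpha\log\alpha$. This is immediate for $\alpha\in\{0,1\}$. For fixed $0<\alpha<1$,
$$
\frac{\partial g}{\partial\beta}=\log\frac{(1-\tau)\tau^2}{\beta^2}
$$
is decreasing in $\beta$. So $g$ is maximized where $\beta=\tau s$, with $s=\sqrt{1-\tau}$. At this point $\alpha=\tau^2/(1+s)$ and $1-\alpha=s(1+s-s^2)$, and
$$
g=-\tau s+2\alpha\log\tau+2(1-\alpha)\log(1+s-s^2).
$$
Using $\log(1+s-s^2)\le s(1-s)$ and then $2s^3/(1+s)\le s^2\le-\log\tau$, we obtain
$$
g\le\alpha\Big[\frac{2s^3-s}{1+s}+2\log\tau\Big]\le\alpha\Big[\log\tau-\frac s2\Big]\le\frac\alpha2\log\alpha.
$$
This proves the claim.

Writing $u=1-\alpha$ and using $\log\alpha\le-u$, it follows that
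$$
h(\alpha)-\alpha\log\alpha+\frac k2g\le u\log\frac1u-\Big(\frac k4-2\Big)\alpha u.
$$
For $\alpha\le1/2$ the right side is nonpositive. For $\alpha\ge1/2$ it is at most
$$
\max_{u>0}\Big[u\log\frac1u-\Big(\frac k8-1\Big)u\Big]=e^{-k/8}\le2\alpha e^{-k/8}.
$$
∎

The next lemma is an instance of the planting trick [1, 15].

**Lemma 3.2.** *With high probability, $|\mathcal H(G)|\ge\exp(N(L-\delta)-O(\log n))$.*

*Proof.* Let $Z_0$ be the expectation of $|\mathcal H|$ in $\mathcal G(n,\lambda/n)$. The likelihood ratio of the planted model with respect to $\mathcal G(n,\lambda/n)$ is $|\mathcal H(G)|/Z_0$. Hence $|\mathcal H(G)|\le Z_0/n$ with planted probability at most $1/n$.

Counting regular graphs by pairings gives
$$
\log Z_0=N\Big[\frac{h(\delta)}\delta+\frac k2\log\frac xe-\log k!\Big]+O(\log n).
$$
The lemma follows because $h(\delta)/\delta\ge\log(e/\delta)-\delta$. ∎

*Proof of Theorem 1.3.* Under the hypothesis of part 1, both $L+2e^{-k/8}$ and $\log x$ are negative. By Lemma 3.1, for every $\epsilon>0$, with high probability no member of $\mathcal H(G)$ has $\tau\ge\epsilon$. Outputting any member therefore achieves almost exact recovery.

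Suppose next that $\lambda>\lambda_{\rm loc}$, and reveal $V$ to the estimator. What remains is a spanning $k$-factor planted in $\mathcal G(N,(\delta\lambda+o(1))/N)$. Gaudio, Sandon, Xu and Yang [7] proved that a spanning $k$-factor cannot be recovered almost exactly when the background average degree exceeds $1/k$ by a constant. This applies because $k\delta\lambda>1$.

It remains to consider $(1+e^{-k/8})\lambda_{\rm glob}\le\lambda\le\lambda_{\rm loc}$. Here $x\le1$ and $\delta<\delta_k\le e^{-k/8}$, while $L\ge4e^{-k/8}$. Let $\widetilde H$ be a uniformly random member of $\mathcal H(G)$. By Lemmas 3.1 and 3.2 and Markov's inequality, with high probability its type satisfies
$$
\tau\ge\alpha\ge\frac{L-\delta}{L+2e^{-k/8}}-o(1)\ge1-\frac{3e^{-k/8}}L-o(1).
$$

Let $\pi_e=\mathbb P(e\in H^*\mid G)$. Every estimator satisfies
$$
\mathbb E[\ell]\ge\frac1{|H^*|}\,\mathbb E\sum_e\min\{\pi_e,1-\pi_e\}\ge\frac1{|H^*|}\,\mathbb E\sum_e\pi_e(1-\pi_e). \tag{11}
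$$
The last expression equals $\mathbb E[\tau(\widetilde H)]$, which is at least $1/4-o(1)$. This completes part 2. In part 3 we have $L\ge4e^{-k/16}$, and the same bounds give the result. ∎

## 4 Efficient estimators and their limits

Color the planted edges red and the other edges blue. Seen from a random edge, the colored graph converges locally to the following tree.

- The root edge is red or blue with odds $k\delta:\lambda$.
- A vertex reached along a red edge is planted and has $k-1$ red child edges.
- A vertex reached along a blue edge is planted with probability $\delta$, and then has $k$ red child edges. Otherwise it has none.
- Every vertex has $\mathrm{Po}(\lambda)$ blue child edges.

Belief propagation with $r$ rounds computes the probability that the root edge is red, given the uncolored tree to depth $r$. Our estimator outputs the edges for which this probability exceeds $1/2$, with $r\to\infty$ slowly. By local convergence and martingale convergence, part 1 of Theorem 1.4 follows from the next lemma. Its proof extends the pruning rules of [7, 20] to an unknown vertex set.

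**Lemma 4.1.** *If $k$ is large, $k\delta\lambda\le1$ and $\lambda\le k/2$, then the uncolored infinite tree almost surely determines the color of every edge.*

*Proof.* We assign *verdicts* to edges, using only the uncolored subtree below each edge. Call an edge *open* if it has no blue verdict. Let $e$ be the parent edge of a vertex $u$. The following rules are clearly correct.

- (R1) If $u$ has at most $k-2$ open child edges, then $e$ is blue.
- (R2) If $u$ has $k$ child edges with red verdicts, then $e$ is blue.
- (R3) If $u$ has exactly $k-1$ open child edges and one of them has a red verdict, then $e$ is red.

*Exhausting (R1).* First apply only (R1), until it gives nothing new. The number of open blue child edges of a vertex is then Poisson, with a mean $y_0\le\lambda$ satisfying
$$
y_0\le\lambda\delta+\lambda\,\mathbb P(\mathrm{Po}(y_0)\ge k-1)\le2/k.
$$

*Finding some red edges.* Next give $e$ a red verdict if there is an infinite descending path of open edges from $u$ on which every vertex has exactly $k-1$ open child edges. This is almost surely correct. If some vertex on the path is planted, then its parent edge and all its open child edges are red, so the whole path is planted and $e$ is red. On the other hand, the expected number of such paths of length $t$ consisting of unplanted vertices is at most $(\lambda y_0^{k-2})^t\to0$.

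A red edge receives this verdict whenever an infinite red path below it meets no open blue child edge. The probability that this fails is the smallest nonnegative solution of $a=1-e^{-y_0}+e^{-y_0}a^{k-1}$, which is at most $3/k$.

*Exhausting all rules.* Now apply (R1)–(R3) until they give nothing new. Let $a\le3/k$ be the probability that a red edge has no verdict. Let $y\le2/k$ be the mean of the Poisson number of open blue child edges of a vertex. By (R3),
$$
a\le1-e^{-y}+a^{k-1}.
$$
By (R2) at planted vertices and (R1) at unplanted ones,
$$
y\le\lambda\delta\cdot ka+\lambda y^{k-1}\le a+\lambda y^{k-1}.
$$
The first inequality gives $a\le2y$. Combining the two,
$$
y\le1-e^{-y}+(2y)^{k-1}+\lambda y^{k-1}\le y-\frac{y^2}3+\frac{y^2}4 .
$$
Hence $y=a=0$, and every edge receives a verdict. ∎

For part 2 we bound a likelihood ratio on the tree, as is done for the hidden community problem in [8, 14].

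*Proof of Theorem 1.4, part 2.* Let $\Lambda_r$ be the likelihood ratio between the uncolored depth-$r$ trees below a red edge and below a blue edge. Put $M_r=\mathbb E_{\rm blue}[\Lambda_r^2]=\mathbb E_{\rm red}[\Lambda_r]$, so that $M_0=1$.

Let $Q_j$ be the law of the uncolored depth-$(r+1)$ tree whose root has $j$ red child edges and $\mathrm{Po}(\lambda)$ blue ones. The law below a red edge is $Q_{k-1}$. The law below a blue edge is $(1-\delta)Q_0+\delta Q_k$.

Under $Q_0$, the subtrees of the root form a Poisson process. The ratio $dQ_j/dQ_0$ equals $\lambda^{-j}$ times the sum, over ordered $j$-tuples of distinct children, of the product of their values of $\Lambda_r$. Squaring, and grouping pairs of tuples by the number $i$ of common children, we get
$$
M_{r+1}\le\frac1{1-\delta}\sum_{i=0}^{k-1}\binom{k-1}i^2i!\,\Big(\frac{M_r}\lambda\Big)^i\le\frac{e^{k^2M_r/\lambda}}{1-\delta}.
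$$
When $\lambda\ge4k^2$ and $\delta\le1/10$, induction gives $M_r\le2$ for all $r$.

Let $\pi$ be the probability that the root edge is red, given the depth-$r$ trees on its two sides. Then $\pi\le\frac{k\delta}\lambda\Lambda_r\Lambda_r'$, where the two ratios are independent given the color. So $\mathbb E_{\rm red}[\pi]\le4k\delta/\lambda$. As in (11), every algorithm of radius $r$ has expected error at least $1-\mathbb E_{\rm red}[\pi]-o(1)$. ∎

## 5 Discussion and future work

For large $k$, regular subgraphs emerge at the first possible moment and are easy to find. A planted regular subgraph is lost either through small modifications, at $\lambda_{\rm loc}$, or through the appearance of nearly disjoint competitors, close to $\lambda_{\rm glob}$. Several questions remain.

- We have not optimized $k_0$, and Theorem 1.2 says nothing about small $k$. Pretti and Weigt [19] predict that the threshold equals $c_k$ for all $k\ge4$.
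- When $\delta<4\delta_k$, Theorem 1.3 in general leaves a window of relative width about $2e^{-k/8}$. Where in it does the transition occur? What are the recovery thresholds for $3\le k\le15$?
- Theorem 1.4 rules out only local algorithms. Do all polynomial-time algorithms fail for $4k^2\le\lambda<\lambda_{\rm glob}$ when $\delta$ is small? Where between $k/2$ and $4k^2$ does belief propagation stop working?

## Appendix A. Edge counts and degrees near the core threshold

*Proof of Lemma 2.2(a).* Fix a set $U$ of size $u=xn$. The variable $e(U)$ is hypergeometric, with mean $(c_k+o(1))u(u-1)/(2n)$. Since $c_k=(1+o(1))k$, a violation of (2) requires a deviation from the mean of at least $t=kxu/100+\sqrt k\,u/2$.

There are at most $(e/x)^u$ choices for $U$. If $x\ge k^{-2}$, Bernstein's inequality bounds the probability of such a deviation by $2\exp(-\sqrt k\,u/C)$, while $(e/x)^u\le k^{3u}$.

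If $x<k^{-2}$, the lower bound in (2) is vacuous. The upper bound fails with probability at most $(2\sqrt k\,x)^{\sqrt k\,u}\le x^{\sqrt k\,u/2}$. For large $k$, the union bound over all $U$ is $O(n^{-2})$. ∎

*Proof of Lemma 2.2(b).* With probability $1-O(n^{-2})$, the graph $G(m)$ has maximum degree at most $\log n$, and for each $j$ it has $np_j(c_k)+O(n^{0.61})$ vertices of degree $j$. Condition on such a degree sequence and pass to the pairing model, which is simple with probability bounded away from zero.

We use the continuous-time peeling process of Janson and Luczak [9], in which half-edges receive independent $\mathrm{Exp}(1)$ lifetimes. A nonempty core is reached at a random time $t$ with two properties.

- The vertices of the core are those with at least $k$ half-edges of lifetime greater than $t$, and these counts are their degrees in the core.
- Up to $O(1)$, the total degree of the core is the value at time $t$ of a death process that starts at $2m-1$ and decreases by $2$ at a rate equal to its current value.

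Apply Hoeffding's inequality on a fine grid of times and use monotonicity between grid points. With probability $1-O(n^{-2})$, uniformly in $t$ and $j$, there are $np_j(c_ke^{-t})+O(n^{0.62})$ vertices with exactly $j$ surviving half-edges. On an event of the same probability, the death process equals $c_kne^{-2t}+O(n^{0.62})$ for all $t$.

Thus, at the stopping time, $x=c_ke^{-t}$ satisfies
$$
x\,\mathbb P(\mathrm{Po}(x)\ge k-1)=x^2/c_k+O(n^{-0.37}).
$$
By part (a), a nonempty core has at least $n/2$ vertices, so $x$ is bounded away from zero. Hence the function $\varphi(x)=x/\mathbb P(\mathrm{Po}(x)\ge k-1)$ satisfies $\varphi(x)=c_k+O(n^{-0.37})$.

The derivative $\varphi'$ is a positive smooth function times
$$
\frac{\mathbb P(\mathrm{Po}(x)\ge k-1)}{x\,p_{k-2}(x)}-1=\sum_{i\ge0}\frac{(k-2)!}{(k-1+i)!}\,x^i-1,
$$
and this expression has a positive derivative. So $\mu$ is the only critical point of $\varphi$, and $\varphi''(\mu)>0$. It follows that $|x-\mu|=O(n^{-0.18})$. The core therefore has $np_j(\mu)+O(n^{0.82})$ vertices of degree $j$, uniformly in $j\ge k$. ∎
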